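\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Large deviations for stochastic conservation laws]
{A Short Proof of the Large Deviations Principles for Stochastic
Scalar Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A viscous scalar conservation law on the circle is perturbed by a
conservative noise, and viscosity and noise are sent to zero together.
Mariani proved a large deviations principle for the associated Young
measures and, at a slower speed, an upper bound with a Jensen--Varadhan
type rate together with a partial lower bound. His proofs rest on a
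separate $\Gamma$-convergence theory. We prove both theorems directly.
The second order lower bound comes from the maximum principle for the
integrated equation. This argument applies to every weak solution of
finite cost, and so it gives the full second order principle.
\end{abstract}

\maketitle

\section{Introduction}

On the Euler scale, the density of an asymmetric particle system
typically follows the entropic solution of a conservation law
\begin{equation}\label{e:cl}
u_t+f(u)_x=0 .
\end{equation}
Other weak solutions occur with exponentially small probability. For the
totally asymmetric exclusion process, Jensen \cite{J} and Varadhan
\cite{V} bounded this probability from above in terms of the positive
part of the entropy production, and found a matching lower bound for
special solutions. Quastel and Tsai \cite{QT} later derived a complete
principle from exact formulas. Their rate is the relaxation of the
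Jensen--Varadhan functional from a class of elementary solutions.

\subsection{Stochastic conservation laws}
Mariani \cite{M} studied the same question for the equation
\begin{equation}\label{e:spde}
du=\Big[-f(u)+\frac\eps2D(u)u_x\Big]_x dt
 +\eps^\gamma\big[a(u)\,\jmath^\eps*dW\big]_x,
\qquad u(0)=u_0^\eps ,
\end{equation}
where $dW$ is a space-time white noise and $\jmath^\eps$ is an
approximate identity. The coefficients are general and $f$ need not be
convex. The only proof of his results known to us is the original one.
It reduces them to the $\Gamma$-convergence theorems of Bellettini,
Bertini, Mariani and Novaga \cite{BBMN} for a deterministic control
problem.

\subsection{Outline of the results}
There are two main theorems in \cite{M}, and we prove both. The first
\cite[Theorem~2.4]{M} is a principle with speed $\eps^{-2\gamma}$ for
Young measures. We obtain it without assuming that the initial datum
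stays away from $0$ and $1$. The second \cite[Theorem~2.8]{M} concerns
the speed $\eps^{-2\gamma+1}$. It gives an upper bound whose rate $H$ is
a weighted positive entropy production, and a lower bound whose rate is
the relaxation of $H$ from the so-called entropy-splittable solutions. We
prove the lower bound with $H$ itself. This was left open in \cite{M},
and to our knowledge it is new. The hypothesis on the initial data in
\cite{M} needs a small correction, explained in Section~\ref{ss:scl}.

\subsection{Outline of the proof}
We keep three ideas from \cite{M} and prove them again: the energy
estimate, the exponential martingales for the upper bounds, and an $L_1$
stability estimate. The last is now needed only for deterministic
controls. The three steps that depended on \cite{BBMN} are replaced as
follows.

\emph{Relaxation.} We regard density and current as the gradient of one
scalar function. The oscillations needed to approximate a Young measure
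are then produced by the explicit formula \eqref{e:mix}. The underlying
fact is the scalar case of the characterization of gradient Young
measures by Kinderlehrer and Pedregal \cite{KP}.

\emph{Exponential tightness in $L_1$.} In \cite{M} this takes a martingale
representation for laws of finite relative entropy, an auxiliary random
parabolic equation, and the compensated compactness theorem of
\cite{BBMN}. We apply It\^o's formula once, to an interaction functional.
Golse and Perthame \cite{GP} used such a functional, which goes back to
Varadhan, in deterministic regularity theory. The choice of entropy is
Tartar's \cite{T}.

\emph{Second order lower bound.} We put a one-dimensional shock profile,
of the kind familiar from \cite{J,V,Po}, on finitely many short segments,
and use no control elsewhere. Errors are measured in the uniform norm of
the primitive, so the maximum principle shows that a region of small
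entropy production needs no control, however irregular the solution is
there. Related comparisons for Burgers' equation appear in
\cite{DOW2,LO}. The segments are located by a blow-up argument. It
follows De Lellis, Otto and Westdickenberg \cite{DOW}, becomes short in
one space dimension, and is given in the appendix. We do not use the
concentration of entropy production on shocks proved in \cite{Ma,AMT}.

Apart from the existence of the process, we rely only on textbook facts
about martingales, large deviations, uniformly parabolic equations and
sets of finite length.

\section{Main results}

\subsection{Notation}
Fix $T>0$ and let $\bb T=\bb R/\bb Z$. We write $\|\cdot\|_p$ and
$\langle\cdot,\cdot\rangle$ for the norm of $L_p(\bb T)$ and the product
of $L_2(\bb T)$, and $\iint$ for the integral in $dt\,dx$, by default
over $[0,T]\times\bb T$. Functions on $\bb T$ are identified with periodic
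functions. Space-time points are denoted by $z=(t,x)$,
$\nabla=(\partial_t,\partial_x)$, and $\mc H^1$ is the one-dimensional
Hausdorff measure. The parameter $\eps$ tends to $0$ along an arbitrary
sequence, and the positive constants $c,C$ do not depend on it.

Let $U$ be the compact space of measurable maps $\bb T\to[0,1]$ with the
$H^{-1}$ distance $d_U$; note that $d_U(u,v)\le C\|u-v\|_1$. Let
$\mc U=C([0,T];U)$ with the uniform distance $d_{\mc U}$. Let $\mc X$ be
the same set with the complete distance $d_{\mc U}(u,v)+\iint|u-v|$.

\subsection{Stochastic conservation laws}\label{ss:scl}
Let $W$ be a cylindrical Brownian motion in $L_2(\bb T)$ on a standard
filtered space $(\Omega,\mathfrak F,\{\mathfrak F_t\},P)$. We always assume:
\begin{itemize}
\item[\textbf{H1)}] $f$ is Lipschitz on $[0,1]$.
\item[\textbf{H2)}] $D$ is Lipschitz and positive on $[0,1]$.
\item[\textbf{H3)}] $a\in C^2([0,1])$ vanishes exactly at $0$ and $1$.
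\item[\textbf{H4)}] The $\jmath^\eps\in H^1(\bb T)$ are probability
densities tending weakly to $\delta_0$, and
\[
\kappa_\eps:=\eps^{2\gamma-2}
\big(\|\jmath^\eps\|_2^2+\eps\|\jmath^\eps_x\|_2^2\big)\to0 .
\]
\item[\textbf{H5)}] $u_0^\eps\in U$ is $\mathfrak F_0$-measurable, and
$\|u_0^\eps-u_0\|_1\le r_\eps$ a.s.\ for some deterministic $u_0\in U$
and $r_\eps\to0$.
\end{itemize}
We denote by $u^\eps$ an adapted $[0,1]$-valued solution of
\eqref{e:spde} with paths in $C([0,T];L_2)\cap L_2([0,T];H^1)$. For small
$\eps$ it exists and is unique \cite[Appendix~A]{M}.

In \cite{M}, H5 asks only for convergence in probability, although the
proofs of the upper bounds treat $u^\eps(0)$ as $u_0$. Some strengthening
is necessary. Indeed, let $u_0=1/2$, and let $u_0^\eps$ equal $0$ with
probability $\eps$ and $1/2$ otherwise. Then $P(u^\eps\equiv0)=\eps$,
while both rates below are infinite at $0$. If only convergence in
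probability is known, choose $r_\eps\to0$ so that
$P(\|u_0^\eps-u_0\|_1\le r_\eps)\to1$, and apply our results conditionally
on this event. The lower bounds then follow for the unconditioned law.
So do the upper bounds, if the complementary event is superexponentially
unlikely.

\subsection{First order large deviations}
Let $\imath$ be the identity of $[0,1]$. Let $\mc M$ be the set of
measurable families $\mu=(\mu_{t,x})$ of probabilities on $[0,1]$ such
that $\mu(\imath)\in\mc U$. Convergence in $\mc M$ means weak convergence
of $dt\,dx\,\mu_{t,x}(d\xi)$ together with convergence of $\mu(\imath)$
in $\mc U$. For $\varphi\in C^\infty([0,T]\times\bb T)$ put
\[
F_\varphi(\mu)=\langle\mu_{T,\cdot}(\imath),\varphi(T)\rangle
-\langle u_0,\varphi(0)\rangle
-\iint\Big[\mu(\imath)\varphi_t+\mu(f)\varphi_x
+\frac12\mu(a^2)\varphi_x^2\Big].
\]

\begin{theorem}\label{t:1}
The laws of $\delta_{u^\eps}$ satisfy a large deviations principle on
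$\mc M$ with speed $\eps^{-2\gamma}$ and rate $\mc I=\sup_\varphi F_\varphi$.
\end{theorem}

\subsection{Entropy-measure solutions}
An \emph{entropy sampler} is a smooth function $\vartheta(\xi,t,x)$ with
compact support in $[0,1]\times[0,T)\times\bb T$. Primes denote
derivatives in $\xi$. With $Q(\xi,t,x)=\int_0^\xi\vartheta'f'$, define for
$u\in\mc X$
\[
P_{\vartheta,u}=-\int\vartheta(u_0(x),0,x)\,dx
-\iint\big[(\partial_t\vartheta)(u,t,x)+(\partial_xQ)(u,t,x)\big].
\]
Thus $u$ is a weak solution of \eqref{e:cl} with datum $u_0$ exactly when
$P_{\vartheta,u}=0$ for all $\vartheta$ affine in $\xi$. It is an
\emph{entropy-measure solution}, $u\in\mc E$, if there is a finite signed
measure $\varrho_u$ on $[0,1]\times[0,T)\times\bb T$ with
\[
P_{\vartheta,u}=\int\vartheta''\,d\varrho_u\qquad\text{for all }\vartheta .
\]
This condition lies between the two equivalent conditions that define
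$\mc E$ in \cite{M}, where the measure is written
$d\xi\,\varrho_u(\xi;dt,dx)$.

\subsection{Second order large deviations}
Set
\[
H(u)=\int\frac{D(\xi)}{a(\xi)^2}\,d\varrho_u^+\quad\text{if }u\in\mc E,
\qquad H(u)=+\infty\quad\text{otherwise.}
\]

\begin{theorem}\label{t:2}
Suppose that $f$ is affine on no interval.
\begin{itemize}
\item[(i)] The laws of $u^\eps$ satisfy a large deviations upper bound on
$\mc X$ with speed $\eps^{-2\gamma+1}$ and rate $H$.
\item[(ii)] If moreover $f\in C^1([0,1])$ and
$\int_{-1/2}^{1/2}|x|\jmath^\eps(x)\,dx=o(\eps)$, they satisfy the lower
bound with the same speed and rate.
\end{itemize}
\end{theorem}

The integral in (ii) is the $W^{-1,1}$ distance from $\jmath^\eps$ to
$\delta_0$. In \cite{M} this distance is assumed to be
$o(\eps^{3/2})$,\footnote{The definition printed there has
$\jmath^\eps-1$. We read $1$ as the unit for convolution, since otherwise
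the hypothesis contradicts $\jmath^\eps\to\delta_0$.} and $f\in C^2$. The
rate in the lower bound of \cite{M} is
$\overline H(u)=\sup_{\mc O\ni u}\inf_{\mc O\cap\mc S}H$, where $\mc O$ is
open and $\mc S$ is the set of entropy-splittable solutions. Since $H$ is
lower semicontinuous by Lemma~\ref{l:H}, we have $H\le\overline H$. Hence
(ii) implies that bound.

\section{Proofs}

\subsection{Bounds and stability}
Write $u=u^\eps$ and $Y=\iint(1+\eps u_x^2)$, so that $Y\ge T$ and
$\eps\iint|u_x|\le\sqrt\eps\,Y$. Let $\{e_k\}_{k\ge1}$ be the trigonometric
basis. As $\langle\jmath^\eps,\jmath^\eps_x\rangle=0$,
\begin{equation}\label{e:trace}
\eps^{2\gamma}\sum_k\big(a(u)\,\jmath^\eps*e_k\big)_x^2
=\eps^{2\gamma}\big[\|\jmath^\eps_x\|_2^2\,a(u)^2
+\|\jmath^\eps\|_2^2\,a'(u)^2u_x^2\big]
\le C\eps\kappa_\eps(1+\eps u_x^2).
\end{equation}
We shall use integral functionals $\Phi(t,u)$ whose Hessian is bounded on
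$L_2(\bb T)$. Let $\Phi'$ be the $L_2$ gradient. It\^o's formula,
justified by mollifying $u$ in $x$, gives
\begin{equation}\label{e:ito}
\Phi(t,u(t))\Big|_0^T=\int_0^T\partial_t\Phi\,dt
+\iint(\Phi')_x\Big[f(u)-\frac\eps2D(u)u_x\Big]
+M_T+O(\eps\kappa_\eps Y).
\end{equation}
The last term is absent if $\Phi$ is linear. By Young's inequality for
convolutions, the continuous local martingale $M$ satisfies
$[M]_T\le\eps^{2\gamma}\iint a(u)^2(\Phi')_x^2$. Recall that any continuous
local martingale starting at $0$ obeys
\begin{equation}\label{e:mart}
\bb E\,e^{\lambda M_T-\lambda^2[M]_T/2}\le1,\qquad
P\big(\sup_t|M_t|\ge\delta,\ [M]_T\le b\big)\le2e^{-\delta^2/(2b)} .
\end{equation}

\begin{lemma}\label{l:bounds}
For small $\eps$ and all $\ell$,
$P(Y>\ell)\le\exp\{-c(\ell-C)\eps^{1-2\gamma}\}$. Moreover the laws of
$u^\eps$ are exponentially tight in $\mc U$ with speed $\eps^{-2\gamma}$.
\end{lemma}

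\begin{proof}
For $\Phi=\int u^2$ the flux term in \eqref{e:ito} vanishes. We get
$2cY\le C+M_T$ and $[M]_T\le C\eps^{2\gamma-1}Y$. If $\lambda$ is a small
multiple of $\eps^{1-2\gamma}$, then
$\lambda M_T-\lambda^2[M]_T/2\ge\lambda(cY-C)$. The first claim follows
from \eqref{e:mart}.

Next, $\langle u(t),e_k\rangle$ is the sum of a $C_k$-Lipschitz function
and a martingale with $d[M]\le C_k\eps^{2\gamma}dt$. The probability that
this martingale oscillates by more than $1/n$ on one of $N$ equal
subintervals of $[0,T]$ is at most $2N\exp\{-c_kNn^{-2}\eps^{-2\gamma}\}$.
For $N=N(k,n,\ell)$ large, this is below
$2^{-k-n}\exp\{-\ell\eps^{-2\gamma}\}$ for all $\eps\le1$. Sum over $k,n$
and apply the Arzel\`a--Ascoli theorem.
\end{proof}

Both lower bounds will come from the next lemma.

\begin{lemma}\label{l:tilt}
Let $g^\eps,R^\eps\in L_2([0,T]\times\bb T)$ and
$w^\eps\in C([0,T];L_2)\cap L_2([0,T];H^1)$ be deterministic, with
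$0\le w^\eps\le1$ and
\begin{equation}\label{e:ctrl}
w^\eps_t+\Big[f(w^\eps)+a(w^\eps)\,\jmath^\eps*g^\eps
-\frac\eps2D(w^\eps)w^\eps_x\Big]_x=R^\eps .
\end{equation}
Suppose that $\iint[(g^\eps)^2+\eps(w^\eps_x)^2]\le C$, that
$\iint|R^\eps|\to0$, and that $\varlimsup\|w^\eps(0)-u_0\|_1<\delta$. Then
for each $\lambda>1$ there is $c>0$ such that, for small $\eps$,
\[
P\Big(\sup_t\|u^\eps(t)-w^\eps(t)\|_1\le\delta\Big)
\ge c\exp\Big\{-\frac\lambda2\eps^{-2\gamma}\iint(g^\eps)^2\Big\}.
\]
\end{lemma}

\begin{proof}
We drop the superscripts. Let $K=\frac12\eps^{-2\gamma}\iint g^2$ and
$d\widetilde P=\exp\{-\eps^{-\gamma}\int_0^T\langle g,dW\rangle-K\}\,dP$.
By Girsanov's theorem, under $\widetilde P$ equation \eqref{e:spde}
acquires the drift $-[a(u)\,\jmath*g]_x$.

Put $\zeta=u-w$ and $l(\zeta)=\sqrt{\zeta^2+s^2}$ with
$s=\eps\sqrt{\kappa_\eps}$. Then $|l'|\le1$, $0<l''\le1/s$ and
$\zeta^2l''\le s$. Write
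$D(u)u_x-D(w)w_x=D(u)\zeta_x+(D(u)-D(w))w_x$. By \eqref{e:trace}, the
$\widetilde P$-drift of $\int l(\zeta)\,dx$ is at most the integral of
\[
|R|+l''(\zeta)\Big[-c\eps\zeta_x^2
+C|\zeta\zeta_x|\big(1+|\jmath*g|+\eps|w_x|\big)
+C\eps\kappa_\eps\big(1+\eps\zeta_x^2+\eps w_x^2\big)\Big].
\]
After completing the square in $\zeta_x$, this is at most
$|R|+C\sqrt{\kappa_\eps}\,(1+|\jmath*g|^2+\eps w_x^2)$ for small $\eps$.
Hence $\|\zeta(t)\|_1\le b_\eps+M_t$, where $M$ is a $\widetilde P$-local
martingale starting at $0$ and $b_\eps=\|w(0)-u_0\|_1+o(1)$ is
deterministic.

Let $A$ be the event in the statement. Since $b_\eps+M$ is a nonnegative
supermartingale, $\widetilde P(A)\ge1-b_\eps/\delta\ge c$. By H\"older's
inequality, $\widetilde P(A)\le P(A)^{1-1/\lambda}e^{(\lambda-1)K}$, and
the claim follows.
\end{proof}

\subsection{Large deviations with speed $\eps^{-2\gamma}$}

\begin{proof}[Proof of Theorem~\ref{t:1}: upper bound]
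Take $\Phi=\langle u,\varphi\rangle$ in \eqref{e:ito}. The viscous term is
$O(\eps)$ after an integration by parts. Thus
$F_\varphi(\delta_u)\le M_T-\frac12\eps^{-2\gamma}[M]_T+o(1)$ with a
deterministic error, and \eqref{e:mart} gives
\[
P\big(F_\varphi(\delta_u)>b\big)\le\exp\{-(b-o(1))\eps^{-2\gamma}\}.
\]
A compact set on which $\mc I>b$ is covered by finitely many of the open
sets $\{F_\varphi>b\}$. This proves the bound for compact sets. The
preimage of a compact subset of $\mc U$ under $\mu\mapsto\mu(\imath)$ is
compact in $\mc M$. So Lemma~\ref{l:bounds} gives exponential tightness,
and the bound extends to closed sets.
\end{proof}

\begin{lemma}\label{l:relax}
If $\mc I(\mu)<\infty$, there are smooth $w^n:[0,T]\times\bb T\to(0,1)$ and
Lipschitz $g^n$ such that $w^n_t+[f(w^n)+a(w^n)g^n]_x=0$ and
\[
\delta_{w^n}\to\mu\ \text{in }\mc M,\qquad\|w^n(0)-u_0\|_1\to0,\qquad
\varlimsup_n\frac12\iint(g^n)^2\le\mc I(\mu).
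\]
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing.} The Riesz theorem shows that
$\mu_{0,\cdot}(\imath)=u_0$ and provides a current $j\in L_2$ with
\[
\mu(\imath)_t+j_x=0,\qquad
\mc C(\mu,j):=\iint\frac{(j-\mu(f))^2}{2\mu(a^2)}\le\mc I(\mu),
\]
where $0/0=0$. We perform three operations in turn, each with its own
small $s>0$.
\begin{itemize}
\item Replace $(\mu,j)$ by $(1-s)(\mu,j)+s(\delta_{1/2},f(1/2))$.
\item Push $\mu$ forward by $\xi\mapsto s+(1-2s)\xi$, and multiply $j$ by
$1-2s$.
\item For $t<0$ set $j=0$ and $\mu_{t,x}=\delta_{\mu_{0,x}(\imath)}$. Then
convolve $(\mu,j)$ in $(t,x)$ with a smooth probability density supported
in $(0,s)\times(-s,s)$.
\end{itemize}
All three preserve the continuity equation. As $s\to0$, they change $\mu$
arbitrarily little in $\mc M$ and $\mu_{0,\cdot}(\imath)$ arbitrarily
little in $L_1$. The first does not increase $\mc C$, and it bounds
$\mu(a^2)$ away from zero. Consequently the other two change $\mc C$
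arbitrarily little. By a diagonal argument it is enough to approximate
the resulting pair, with its own initial datum and its cost $\mc C$.

\emph{Step 2: passing to gradients.} Let $V$ be a smooth function on
$[0,T]\times\bb R$ with $\nabla V=(-j,\mu(\imath))$. Let
$E=(j-\mu(f))/\mu(a^2)$, and let $\pi_z$ be the image of $\mu_z$ under
\[
\xi\mapsto\big(-f(\xi)-a(\xi)^2E(z),\ \xi\big).
\]
The measures $\pi_z$ depend continuously on $z$ and are carried by one
compact convex set $K\subset\bb R\times(0,1)$. The mean of $\pi_z$ is
$\nabla V(z)$. With $\mc L(\tau,\xi)=(\tau+f(\xi))^2/(2a(\xi)^2)$ we have
$\iint\pi_z(\mc L)=\mc C(\mu,j)$.

We shall find smooth $\phi^n$ with the following properties: $\phi^n-V$ is
periodic in $x$, vanishes at $t=0$ and tends to $0$ uniformly;
$\operatorname{dist}(\nabla\phi^n,K)\to0$ uniformly; and
$\delta_{\nabla\phi^n}\to\pi$ as Young measures. Then $w^n=\phi^n_x$ and
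$g^n=-(\phi^n_t+f(w^n))/a(w^n)$ are as required, because
$\frac12(g^n)^2=\mc L(\nabla\phi^n)$.

\emph{Step 3: oscillations.} Fix a rectangle $R$ and a probability $\pi$
on $K$ with mean $\bar\pi$. We claim that there is a smooth $\psi$ with
$\nabla\psi\in K$ such that, on $R$, $\psi$ is arbitrarily close to
$\bar\pi\cdot z$ uniformly and the distribution of $\nabla\psi$ is
arbitrarily close to $\pi$ weakly.

By approximation and mollification, it suffices to treat finitely
supported $\pi$ and to find a piecewise affine $\psi$. For one atom take
$\psi$ linear. To pass from $\pi$ to $(1-s)\pi+s\delta_p$, let $\Xi$ be the
primitive of the indicator of $\bb Z+[0,s]$ with $\Xi(0)=0$, and replace
$\psi$ by
\begin{equation}\label{e:mix}
\psi(z)+\frac1n\,\Xi\big(n(p\cdot z-\psi(z))\big).
\end{equation}
As $n\to\infty$ this tends uniformly to $(1-s)\psi+s\,p\cdot z$. On each
affine piece of $\psi$ with $\nabla\psi\ne p$, its gradient is $p$ on a
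fraction of the area tending to $s$, and $\nabla\psi$ on the rest. On the
other pieces it is $p$. The claim follows by induction.

Now partition $[0,T]\times[0,1]$ into small rectangles $R$ with centres
$z_R$. Next choose smooth cutoffs $0\le\chi_R\le1$, supported inside $R$
and equal to $1$ on most of $R$. Finally choose $\psi_R$ for $\pi_{z_R}$
by the claim, and put
\[
\phi=V+\sum_R\chi_R\,\big(\psi_R-\nabla V(z_R)\cdot z\big),
\]
extending the sum periodically. On $R$, the gradient $\nabla\phi$ is
uniformly close to $(1-\chi_R)\nabla V(z_R)+\chi_R\nabla\psi_R\in K$.
Refining the three choices gives the sequence $\phi^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}: lower bound]
Let $\mc O$ be a neighbourhood of $\mu$, with $\mc I(\mu)<\infty$. There is
$\delta>0$ such that, for all large $n$,
$\sup_t\|u(t)-w^n(t)\|_1\le\delta$ implies $\delta_u\in\mc O$. For fixed
$n$, the pair $w=w^n$, $g=g^n$ solves \eqref{e:ctrl} with
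\[
R^\eps=\Big[a(w)(\jmath^\eps*g-g)-\frac\eps2D(w)w_x\Big]_x ,
\]
which tends to $0$ in $L_1$. Apply Lemma~\ref{l:tilt}, and then let
$\lambda\downarrow1$ and $n\to\infty$.
\end{proof}

\subsection{Large deviations with speed $\eps^{-2\gamma+1}$}
From now on $f$ is affine on no interval. Call a sampler \emph{admissible}
if $0\le\vartheta''\le D/a^2$.

\begin{lemma}\label{l:H}
For $u\in\mc X$, $H(u)$ is the supremum of $P_{\vartheta,u}$ over admissible
samplers. In particular $H$ is lower semicontinuous.
\end{lemma}

\begin{proof}
For $u\in\mc E$ this is the dual description of the positive part of a
measure. So it suffices to show that $u\in\mc E$ whenever the supremum,
say $b$, is finite. The samplers affine in $\xi$ form a vector space of
admissible samplers, so $P_{\vartheta,u}$ vanishes on them. Hence
$P_{\vartheta,u}=\varrho(\vartheta'')$ for a linear functional $\varrho$.

Let $2c=\min D/a^2$, and let $\zeta$ be a test function with
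$|\zeta|\le c$. Choose a smooth $\varphi(t)$ that decreases from $1$ to $0$,
equals $1$ on the support of $\zeta$, and vanishes near $T$. Then
$0\le\zeta+c\varphi\le2c$, so $\varrho(\zeta+c\varphi)\le b$. Taking
$\vartheta=\xi^2\varphi/2$ shows $|\varrho(\varphi)|\le1$. Thus
$\varrho(\zeta)\le b+c$, and $\varrho$ is a finite measure.
\end{proof}

For Lipschitz $\eta$ let $q'=\eta'f'$ and
\[
\Gamma_\eta(\xi_1,\xi_2)=(\xi_2-\xi_1)\big(q(\xi_2)-q(\xi_1)\big)
-\big(f(\xi_2)-f(\xi_1)\big)\big(\eta(\xi_2)-\eta(\xi_1)\big).
\]
Since $f'$ is not a.e.\ constant on any interval, the Cauchy--Schwarz
inequality shows that the continuous function $\Gamma_f$ is positive off
the diagonal. Also $\Gamma_\eta$ is linear in $\eta$, and
$|\Gamma_\eta|\le C\int|\eta'|$. Smoothing a large multiple of $f$, we find
for each $\delta>0$ a smooth $\eta$ such that
\begin{equation}\label{e:coer}
|\xi_2-\xi_1|\le\delta+\Gamma_\eta(\xi_1,\xi_2)\qquad\text{on }[0,1]^2 .
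\end{equation}
For $0<y<1$ write $\nabla_yF(x)=F(x+y)-F(x)$ and $A_yu(x)=\int_x^{x+y}u$.
Then $0\le A_yu\le y$, and \eqref{e:coer} gives
\begin{equation}\label{e:aver}
|u-h^{-1}A_hu|\le\delta+\frac1h\int_0^h\Gamma_\eta\big(u,u(\cdot+y)\big)\,dy .
\end{equation}

\begin{lemma}\label{l:tight}
The laws of $u^\eps$ are exponentially tight in $\mc X$ with speed
$\eps^{-2\gamma+1}$.
\end{lemma}

\begin{proof}
Fix $\delta$ and $\eta$ as in \eqref{e:coer}; constants may depend on
$\eta$ but not on $h$. The functional
$\Phi_y(u)=\int A_yu\,\nabla_y\eta(u)\,dx$ has gradient
\[
\Phi_y'(x)=\eta'(u(x))\big[A_yu(x-y)-A_yu(x)\big]+\int_{x-y}^x\nabla_y\eta(u).
\]
For $y\le h$ we thus have $|\Phi_y|\le Ch$ and
$|(\Phi_y')_x|\le C(1+h|u_x|)$. The flux term in \eqref{e:ito} is the
derivative of $\Phi_y$ in the direction $-f(u)_x$, namely
\[
-\int\big[\nabla_yf(u)\,\nabla_y\eta(u)+A_yu\,(\nabla_yq(u))_x\big]dx
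=\int\Gamma_\eta\big(u,u(\cdot+y)\big)\,dx .
\]
Apply \eqref{e:ito} to $\Phi=h^{-1}\int_0^h\Phi_y\,dy$ and use
\eqref{e:aver}. For $\eps\le h^2$ the result is
\[
\iint|u-h^{-1}A_hu|\le\delta T+ChY+|M_T|,\qquad
[M]_T\le C\eps^{2\gamma-1}h^2Y .
\]
Given $N$, choose first $\ell$ large and then $h\le\delta$ small. By
Lemma~\ref{l:bounds} and \eqref{e:mart}, outside an event of probability
$C\exp\{-N\eps^{1-2\gamma}\}$ we have $ChY\le Ch\ell\le\delta$ and
$|M_T|\le\delta$, and $u$ lies in a fixed compact subset of $\mc U$.

The map $h^{-1}A_h$ is continuous from $\mc U$ to $\mc X$, and
$d_{\mc U}(u,h^{-1}A_hu)\le h$. So, outside the same event, $u$ is within
distance $(T+3)\delta$ of a fixed compact subset of $\mc X$. As $\delta$
and $N$ are arbitrary and $\mc X$ is complete and separable, this is
equivalent to exponential tightness \cite[Chapter~3]{FK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}: upper bound]
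Let $\vartheta$ be admissible and take $\Phi=\int\vartheta(u,t,x)\,dx$, so
that $(\Phi')_x=\vartheta''u_x+O(1)$. By \eqref{e:ito} and the inequality
$a^2(\vartheta'')^2\le D\vartheta''$,
\[
P_{\vartheta,u}=M_T-\frac\eps2\iint D\vartheta''u_x^2+o(1)Y
\le M_T-\frac12\eps^{1-2\gamma}[M]_T+o(1)Y,
\]
where $o(1)$ is bounded by a deterministic null sequence. Hence
\[
P(P_{\vartheta,u}>b)\le P(Y>\ell)+\exp\{-(b-o(1)\ell)\eps^{1-2\gamma}\}.
\]
By Lemma~\ref{l:bounds} the first term is negligible for large $\ell$. By
Lemma~\ref{l:H}, a compact set on which $H>b$ is covered by finitely many
of the open sets $\{P_{\vartheta,\cdot}>b\}$. This proves the bound for
compact sets, and Lemma~\ref{l:tight} extends it to closed sets.
\end{proof}

We turn to the lower bound. Assume the hypotheses of (ii) and fix
$v\in\mc X$ with $H(v)<\infty$. Let $V$ be its \emph{potential}, a Lipschitz
function on $[0,T]\times\bb R$ with $\nabla V=(-f(v),v)$. For a space-time
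set $A$, let $H(v;A)=\int_{[0,1]\times A}Da^{-2}\,d\varrho_v^+$. Put
$L=1+\max|f'|$ and
\[
\Delta(z,r)=z+\{(t,x):-r\le t\le0,\ |x|\le L|t|\}.
\]
This triangle has \emph{apex} $z$, and its earliest side is its
\emph{base}. Small triangles are also regarded as subsets of
$(0,T)\times\bb T$.

A \emph{shock} is a weak solution of \eqref{e:cl} on $\bb R^2$ equal to
distinct constants $v_\pm\in[0,1]$ on $\{\pm(x-\sigma t)>0\}$. We identify
it with its potential $S=v_\pm x-f(v_\pm)t$. Let $\hat f$ be the affine
function that agrees with $f$ at $v_\pm$. Its slope is $\sigma$, so
$|\sigma|\le L-1$. On the interval $I$ between $v_-$ and $v_+$ put
\[
b=s(\hat f-f),\qquad s=\operatorname{sgn}(v_+-v_-).
\]
Since $\int_{v_-}^{v_+}\eta'(f'-\sigma)=\int_I\eta''b$, the measure
$\varrho$ of the shock is $b(\xi)\,d\xi\,dt$ on $I\times\{x=\sigma t\}$. Its
cost per unit time is therefore $c(S)=\int_Ib^+Da^{-2}\,d\xi$.

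The next statement is proved in the appendix.

\begin{proposition}\label{p:blow}
For each $\omega>0$ there is a Borel set $J\subset(0,T)\times\bb T$ with
$\mc H^1(J)<\infty$ and the following properties.
\begin{itemize}
\item[(a)] If $z\in((0,T)\times\bb T)\setminus J$, there are arbitrarily
small $r$ for which some smooth $\psi$ satisfies, on $\Delta(z,r)$,
\[
0\le\psi_x\le1,\qquad|\psi_t+f(\psi_x)|\le\omega,\qquad|V-\psi|\le\omega r .
\]
\item[(b)] For $\mc H^1$-a.e.\ $z\in J$ there is a shock $S$ such that, for
each $\omega'>0$, arbitrarily small triangles $\Delta=\Delta(z,r)$ satisfy
\[
\max_\Delta|V-V(z)-S(\cdot-z)|\le\omega'r,\qquad
r\,c(S)\le H(v;\Delta)+\omega'r,\qquad r\le2\mc H^1(J\cap\Delta).
\]
\end{itemize}
\end{proposition}

We also recall Vitali's theorem \cite[Theorem~1.10]{Fa}. Suppose that every
point of a measurable set $J$ lies in members of arbitrarily small positive
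diameter of a family of closed sets. Then there is a countable disjoint
subfamily that either covers $\mc H^1$-almost all of $J$ or has an infinite
sum of diameters.

\begin{proof}[Proof of Theorem~\ref{t:2}: lower bound]
\emph{Step 1: the control.} Fix $\omega\in(0,1)$, let $J$ be as above, and
choose $\omega'>0$ with $2\omega'\mc H^1(J)\le\omega$. The heights of
disjoint triangles as in (b) have sum at most $2\mc H^1(J)$. So Vitali's
theorem provides finitely many disjoint ones, $\Delta_i=\Delta(z_i,r_i)$
with shocks $S_i$, such that
\begin{equation}\label{e:cover}
\mc H^1\Big(J\setminus\bigcup_i\Delta_i\Big)\le\omega,\qquad
\omega'\sum_ir_i\le\omega,\qquad\sum_ir_i\,c(S_i)\le H(v)+\omega .
\end{equation}
For each of these shocks put
$N(\xi)=|b(\xi)|+\omega'|\xi-v_-||\xi-v_+|$, and define $p$ and $G$ on
$\bb R$ by
\[
\tfrac12D(p)p'=sN(p),\qquad p(0)=\tfrac12(v_-+v_+),\qquad
a(p)G=2s\,(b(p)-\omega')^+ .
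\]
Then $p$ is monotone, with $p\to v_\pm$ and $p'\to0$ at $\pm\infty$. Since
$b(v_\pm)=0$, the function $G$ is Lipschitz with compact support. The
identity $2b^+=b+|b|$ and the substitution $\xi=p(y)$ give
\begin{equation}\label{e:prof}
\big|f(p)-\hat f(p)+a(p)G-\tfrac12D(p)p'\big|\le3\omega',\qquad
\frac12\int G^2=\int_I\frac D{a^2}\frac{((b-\omega')^+)^2}{N}\le c(S).
\end{equation}
With $z_i=(t_i,x_i)$, let $g^\eps$ be the periodization of
\[
\sum_i\mathbf 1_{(t_i-r_i,t_i]}(t)\,
G_i\Big(\frac{x-x_i-\sigma_i(t-t_i)}\eps\Big).
\]
The $i$-th term is supported within $O(\eps)$ of a segment contained in
$\Delta_i$. For small $\eps$ the terms thus have disjoint supports, and
\begin{equation}\label{e:cost}
\frac1{2\eps}\iint(g^\eps)^2\le H(v)+\omega,\qquad
\sup|\jmath^\eps*g^\eps-g^\eps|
\le\frac C\eps\int_{-1/2}^{1/2}|x|\jmath^\eps\,dx\to0 .
\end{equation}

\emph{Step 2: the controlled solution.} Extend $f,D,a$ continuously by
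constants outside $[0,1]$. Let $\phi^\eps$, with $\phi^\eps-V$ periodic in
$x$, solve
\[
\mc R^\eps[\phi]:=\phi_t+f(\phi_x)+a(\phi_x)\,\jmath^\eps*g^\eps
-\frac\eps2D(\phi_x)\phi_{xx}=0,
\]
starting from a mollification of $V(0,\cdot)$ at scale $\eps$. Between
consecutive jump times of $g^\eps$, this is a uniformly parabolic equation
in one space variable with bounded Lipschitz coefficients. It therefore
has a classical solution \cite[Chapters~V--VI]{LSU}; at jump times we use
left time derivatives. The function $w^\eps=\phi^\eps_x$ solves
\eqref{e:ctrl} with $R^\eps=0$. Testing against $(w^\eps-1)^+$ and
$(w^\eps)^-$ gives $0\le w^\eps\le1$. Testing against $w^\eps$ gives
\[
\eps\iint(w^\eps_x)^2\le C+\frac C\eps\iint(g^\eps)^2\le C .
\]
Hence $\phi^\eps_t+f(w^\eps)\to0$ in $L_2$. Together with
$|\phi^\eps_x|\le1$, this makes the $\phi^\eps$ equicontinuous. Let $\phi$
be any uniform limit point. It satisfies $\phi(0,\cdot)=V(0,\cdot)$,
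$|\phi_x|\le1$ and $|\phi_t|\le\max|f|$.

\emph{Step 3: comparison in a triangle.} Let $\Delta$, of height $r$, be
either one of the $\Delta_i$, or a triangle as in (a) that meets no
$\Delta_i$. Put $\bar\omega=\omega'$ in the first case and
$\bar\omega=\omega$ in the second. We claim that
\begin{equation}\label{e:comp}
\max_\Delta\pm(\phi-V)\le\max_{\text{base of }\Delta}\pm(\phi-V)
+6\bar\omega r .
\end{equation}
Move the apex to the origin. In the second case let $\psi^\eps=\psi$. In
the first let
\[
\psi^\eps(t,x)=V(0,0)-\hat f(0)t+\eps\int_0^{(x-\sigma t)/\eps}p(y)\,dy,
\]
so that $\nabla\psi^\eps=(-\hat f(p),p)$ and $\psi^\eps\to V(0,0)+S$. In both
cases $\psi^\eps$ converges uniformly on $\Delta$ to a function within
$\bar\omega r$ of $V$. By (a), \eqref{e:prof} and \eqref{e:cost},
$|\mc R^\eps[\psi^\eps]|\le3\bar\omega+o(1)$ on $\Delta$ minus its base.

For small $\tau>0$ consider, on $\Delta'=\Delta\cap\{t\le-2\tau\}$, the $C^2$
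function
\[
Z=K\big((|x|+Lt+\tau)^+\big)^3 .
\]
It equals $K\tau^3$ on the lateral sides. It satisfies $Z_t=L|Z_x|$, so
that $Z_t+f(\xi+Z_x)\ge f(\xi)$ for all $\xi$. It vanishes for
$|x|\le(L-1)|t|+\tau$, and on the rest of $\Delta'$ both
$\jmath^\eps*g^\eps$ and $\eps\psi^\eps_{xx}$ tend to $0$ uniformly.
Therefore
\[
\mc R^\eps\big[\psi^\eps+Z+4\bar\omega(t+r)\big]\ge\bar\omega-o(1)>0 .
\]
It follows that $\phi^\eps-\psi^\eps-Z-4\bar\omega(t+r)$ attains its
maximum over $\Delta'$ on the base or on the lateral sides. A large $K$,
independent of $\eps$, excludes the lateral sides. Now let $\eps\to0$.
Every interior point of $\Delta$ lies in $\Delta'\cap\{Z=0\}$ for small
$\tau$, so we obtain \eqref{e:comp} with the plus sign. For the minus sign
use $\psi^\eps-Z-4\bar\omega(t+r)$.

\emph{Step 4: global comparison.} Fix a sign and let
$\Psi=\pm(\phi-V)-7\omega t$. This function on $[0,T]\times\bb T$ vanishes
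at $t=0$, and its Lipschitz constant is bounded in terms of $f$ alone. For
each level $y\in(0,\max\Psi)$ choose a point $z(y)$ of least time at which
$\Psi=y$. That time belongs to $(0,T)$, and $\Psi\le y$ up to that time.

The point $z(y)$ lies in $J\cup\bigcup_i\Delta_i$. Otherwise \eqref{e:comp},
applied to a small triangle as in (a) with apex $z(y)$, would give
$y\le y+6\omega r-7\omega r$.

If $y<y'$ and both $z(y)$ and $z(y')$ lie in $\Delta_i$, then $\Psi\le y$ on
the base of $\Delta_i$, and \eqref{e:comp} gives $y'\le y+6\omega'r_i$. So
the levels with $z(y)\in\Delta_i$ lie in an interval of length
$6\omega'r_i$. The remaining levels lie in
$\Psi(J\setminus\bigcup_i\Delta_i)$, a set of measure at most
$\operatorname{Lip}(\Psi)\,\omega$. By \eqref{e:cover},
$\max\Psi\le(6+\operatorname{Lip}\Psi)\,\omega$. Since $\phi$ was an
arbitrary limit point,
\[
\varlimsup_\eps d_{\mc U}(w^\eps,v)\le\varlimsup_\eps\sup|\phi^\eps-V|
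\le C_0\,\omega,
\]
where $C_0$ depends only on $f$ and $T$.

\emph{Step 5: conclusion.} Apply Lemma~\ref{l:tilt} with $\delta=\omega$,
and use \eqref{e:cost}. Letting $\lambda\downarrow1$ and
$\omega\downarrow0$, we get
\begin{equation}\label{e:low}
\varliminf_\eps\eps^{2\gamma-1}\log P(u^\eps\in\mc O)\ge-H(v)
\end{equation}
for every neighbourhood $\mc O$ of $v$ in $\mc U$. Finally let $\mc O\ni v$
be open in $\mc X$. By Lemma~\ref{l:tight} there is a compact
$\mc K\subset\mc X$ with
$P(u^\eps\notin\mc K)\le\exp\{-(H(v)+1)\eps^{1-2\gamma}\}$ for small $\eps$.
The set $\mc K\setminus\mc O$ is compact in $\mc X$, hence closed in
$\mc U$. Thus \eqref{e:low} holds for $\mc O\cup\mc K^c$, and therefore for
$\mc O$.
\end{proof}

\appendix
\section{Blow-up of entropy-measure solutions}

We prove Proposition~\ref{p:blow}. Besides the differentiation of measures,
we use two standard facts about a Borel set $J$ in the plane.
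\begin{itemize}
\item[\textbf{G1)}] If $\nu$ is a Radon measure and
$\varlimsup_{r\to0}\nu(B(z,r))/r\ge\theta>0$ for all $z\in J$, then
$\mc H^1|_J\le2\nu/\theta$ \cite[Theorem~2.56]{AFP}. In particular, the
upper density of a Radon measure is finite $\mc H^1$-a.e.
\item[\textbf{G2)}] Let $\mc H^1(J)<\infty$. Suppose that for a.e.\ $z\in J$
one line through $0$ carries all vague limit points of
$\mc H^1|_{(J-z)/r}$ as $r\to0$. Then for a.e.\ $z\in J$ these measures
converge to $\mc H^1$ on that whole line. This is the tangent line
criterion for rectifiability; see \cite[Theorems~6.2 and~15.19]{Mat} and
\cite[Theorem~2.83]{AFP}.
\end{itemize}

Let $\nu$ be the space-time marginal of $|\varrho_v|$. Disintegrate
$\varrho_v=m_z(d\xi)\,\nu(dz)$, where each signed measure $m_z$ has total
variation $1$. The rescaled solution $v(z+r\,\cdot)$ has potential
$(V(z+r\,\cdot)-V(z))/r$, and its marginal measure is $\nu(z+r\,\cdot)/r$.

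\begin{proof}[Proof of Proposition~\ref{p:blow}]
\emph{Step 1: compactness.} Let $v_n$ be rescalings whose marginal measures
are locally bounded on an open set. Along a subsequence their potentials
converge locally uniformly, and hence so does $A_hv_n$ for each $h$. Let
$\varphi\ge0$ be a cutoff. Test the measure
$\nabla_y[\eta(v_n)_t+q(v_n)_x]$ against the Lipschitz function
$\varphi A_yv_n$. Since $0\le A_yv_n\le y$ and
$\nabla A_yv_n=(-\nabla_yf(v_n),\nabla_yv_n)$, we get
\[
\iint\varphi\,\Gamma_\eta\big(v_n(t,x),v_n(t,x+y)\big)\le C_{\eta,\varphi}\,y .
\]
By \eqref{e:aver}, $v_n-h^{-1}A_hv_n\to0$ in $L_{1,\rm loc}$ as $h\to0$,
uniformly in $n$. So the subsequence converges in $L_{1,\rm loc}$ to a weak
solution $w$.

\emph{Step 2: cones.} Put $\chi_\xi=\mathbf 1_{\{w>\xi\}}$ and
$e(\xi)=(1,f'(\xi))$. As in the kinetic formulation of \cite{LPT},
Fubini's theorem gives
\begin{equation}\label{e:kin}
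\eta(w)_t+q(w)_x=\int_0^1\eta'(\xi)\,e(\xi)\cdot\nabla\chi_\xi\,d\xi .
\end{equation}
Call $d=\pm e(\xi)$ \emph{increasing at level} $\xi$ if
$d\cdot\nabla\chi_\xi\ge0$. Let $d_1,d_2$ be linearly independent and
increasing at levels $\xi_1<\xi_2$. Moving first along $d_2$ and then along
$d_1$, we have for $s_1,s_2>0$ and a.e.\ $z$
\begin{equation}\label{e:chain}
\chi_{\xi_2}(z)\le\chi_{\xi_2}(z+s_2d_2)\le\chi_{\xi_1}(z+s_2d_2)
\le\chi_{\xi_1}(z+s_2d_2+s_1d_1),
\end{equation}
provided the path stays in the domain of $w$. Let $\overline w(z)$ and
$\underline w(z)$ be the essential upper and lower limits of $w$ at $z$. Let
$C(d_1,d_2)$ be the open cone $\{s_1d_1+s_2d_2:s_1,s_2>0\}$. If $w$ is
defined on all of $\bb R^2$, then \eqref{e:chain} yields
\begin{equation}\label{e:cone}
z'-z\in C(d_1,d_2)\ \text{ and }\ \overline w(z)>\xi_2
\quad\Longrightarrow\quad\underline w(z')\ge\xi_1 .
\end{equation}
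We shall use repeatedly that $f'$ takes infinitely many values on any
subset of full measure of an interval.

\emph{Step 3: proof of (a).} Consider rescalings whose marginal measures
of the unit disc tend to $0$. For their limit $w$, \eqref{e:kin} shows that
both $\pm e(\xi)$ are increasing in the disc at a.e.\ level. Suppose that
$\underline w(z)<\overline w(z)$ at some point. Choose two such levels
$\xi_1<\xi_2$ strictly between these values, with $f'(\xi_1)\ne f'(\xi_2)$.
Then \eqref{e:chain} gives $\chi_{\xi_2}(z')\le\chi_{\xi_1}(z'')$ for a.e.\
$z',z''$ near $z$, which is absurd.

Thus $w$ is continuous, and its potential is a $C^1$ solution of
$\psi_t+f(\psi_x)=0$. Mollify this potential on the compact subset
$\Delta(0,1/(2L))$ of the disc. Arguing by contradiction, we find
$\theta>0$ such that the conclusion of (a) holds on $\Delta(z,r/(2L))$
whenever $B(z,r)\subset(0,T)\times\bb R$ and $\nu(B(z,r))<\theta r$. Hence
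(a) holds for
\[
J=\Big\{z\in(0,T)\times\bb T:\ \varliminf_{r\to0}\nu(B(z,r))/r\ge\theta\Big\}.
\]
By G1, $\mc H^1|_J\le2\nu/\theta$, and so $\mc H^1(J)<\infty$.

\emph{Step 4: blow-ups at $J$ produce entropy on a line.} At
$\mc H^1$-a.e.\ $z_0\in J$, the measures $\nu$ and $H(v;\cdot)$ have finite
upper density. Moreover, a.e.\ $z_0$ is a $\nu$-Lebesgue point of
$z\mapsto m_z(\zeta)$ for all $\zeta\in C([0,1])$. Fix such a point. By
Step~1, every sequence $r\to0$ has a subsequence along which
$v(z_0+r\,\cdot)\to w$ and $\nu(z_0+r\,\cdot)/r\to\nu_\infty$ on $\bb R^2$.
The limits satisfy
\[
\eta(w)_t+q(w)_x=m_{z_0}(\eta'')\,\nu_\infty,\qquad
0\in\Sigma:=\operatorname{supp}\nu_\infty .
\]
Test \eqref{e:kin} against a function with $\nu_\infty$-integral $1$. This
shows that $m_{z_0}(\eta'')=\int\eta'k$ for a bounded function $k$, which
is thereby determined by $z_0$ alone. It is not a.e.\ zero, and $\int k=0$.
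Using \eqref{e:kin} again,
\begin{equation}\label{e:split}
e(\xi)\cdot\nabla\chi_\xi=k(\xi)\,\nu_\infty\qquad\text{for a.e.\ }\xi .
\end{equation}

Let $[\alpha,\beta]$ be the smallest interval outside which $k=0$ a.e. At
a.e.\ level above $\beta$ both directions $\pm e(\xi)$ are increasing. If
$\overline w>\beta$ at some point, \eqref{e:cone} would therefore give
$w>\beta$ a.e., and \eqref{e:split} would give $k=0$. Thus $w\le\beta$, and
likewise $w\ge\alpha$. By \eqref{e:split}, for a.e.\ $\xi$ with $k(\xi)\ne0$
the function $\chi_\xi$ is nonconstant near each point of $\Sigma$. Hence
\begin{equation}\label{e:osc}
\underline w=\alpha\quad\text{and}\quad\overline w=\beta\qquad\text{on }\Sigma .
\end{equation}

Since $k$ takes both signs and $(\alpha,\beta)$ is connected, some
$\xi_*\in(\alpha,\beta)$ has the following property: each of its
neighbourhoods meets both $\{k\ge0\}$ and $\{k\le0\}$ in positive measure.
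Then both $e(\xi_*)$ and $-e(\xi_*)$ are limits of directions increasing at
levels in $(\alpha,\beta)$. Let $\Lambda=\bb R\,e(\xi_*)$; the choice of this
line involves only $k$.

Given $z\notin\Lambda$, take a direction $d$, increasing at a level in
$(\alpha,\beta)$, that is parallel to neither $z$ nor $e(\xi_*)$. One of
$\pm z$ lies in $C(d,e(\xi_*))$ or in $C(d,-e(\xi_*))$. It then lies in
$C(d,d')$ for some $d'$ increasing at a level in $(\alpha,\beta)$. By
\eqref{e:cone} and \eqref{e:osc}, the points $0$ and $z$ cannot both belong
to $\Sigma$. We conclude that $\Sigma\subset\Lambda$.

\emph{Step 5: proof of (b).} Since $\mc H^1|_J\le2\nu/\theta$, Step~4
verifies the hypothesis of G2. So for a.e.\ $z_0\in J$ we have
$\mc H^1|_{(J-z_0)/r}\to\mc H^1|_\Lambda$, and consequently $\Sigma=\Lambda$.

The sum of $\Lambda$ and a nonempty open cone contains one of the two open
half-planes bounded by $\Lambda$. Apply \eqref{e:cone} and \eqref{e:osc}
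with $z\in\Lambda$ and with levels tending to $\beta$ from below. This gives
$w=\beta$ on one half-plane. Taking $z'\in\Lambda$ and levels tending to
$\alpha$ from above gives $w=\alpha$ on a half-plane, necessarily the other
one. Thus $w$ is a shock $S$.

Along the chosen sequence $r\to0$ the rescaled potentials converge to $S$
uniformly on $\Delta(0,1)$, which gives the first inequality in (b).
Admissible samplers supported inside $\Delta(0,1)$ pass to the limit, so
\[
c(S)\le\varliminf r^{-1}H\big(v;\Delta(z_0,r)\big)<\infty ,
\]
which gives the second. The interior of $\Delta(0,1)$ meets $\Lambda$ in a
segment of length at least $1$, which gives the third.
\end{proof}

\end{document}
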